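# The Price of Adaptivity for Sketches: A Universal Theorem with Tight Exponent 5/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose an estimation problem has a linear sketch of $S$ bits that is correct on each fixed input. We show that it then has a streaming algorithm that is correct on $m$ adaptively chosen insertions and deletions, has the same approximation guarantee, and uses $S^{5/2}\operatorname{polylog}(mS)$ bits. No geometric structure is assumed, and the dimension does not appear. The exponent $5/2$ is optimal: we prove an unconditional matching lower bound against arbitrary algorithms. We also give a robust $(1+\varepsilon)$-approximation of $F_p$ for every $p>2$ in the optimal space $n^{1-2/p}$, up to $\operatorname{poly}(\log n,1/\varepsilon)$ factors, and derive consequences for adaptive distance estimation.

## 1. Introduction

Cherapanamjeri and Nelson [CN20] proposed a generic way to make a randomized sketch withstand adaptive queries. It multiplies the memory by about the dimension, so it gives up the compression that the sketch provided. We determine the memory that a generic transformation really needs.

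### Model

A *stream* is a string $\sigma$ of at most $m$ updates. In a *turnstile* stream, each update adds a polynomially bounded integer to a coordinate of a vector in $\mathbb Z^n$. An *estimation problem* assigns to each stream an interval $I(\sigma)$ of acceptable answers. This covers additive approximation, multiplicative approximation and promise decision problems.

An algorithm is *robust* if all its answers are acceptable with probability $1-\delta$, even when an unbounded adversary chooses each update after seeing the earlier answers. Space is the number of bits kept between updates, including stored random bits.

A *composable sketch of size $S$* consists of a random $S$-bit seed $r$, an $S$-bit summary $\mathrm{sk}_r(\sigma)$, a merge operation $\oplus_r$ and a decoder, such that
$$\mathrm{sk}_r(uv)=\mathrm{sk}_r(u)\oplus_r \mathrm{sk}_r(v),\qquad \Pr_r[\mathrm{dec}(r,\mathrm{sk}_r(\sigma))\in I(\sigma)]\ge 2/3\quad\text{for each fixed }\sigma .$$
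Every linear sketch is composable. Under suitable conditions, all turnstile algorithms can be replaced by linear sketches [LNW14, JLY26].

### Previous results

The known generic transformations multiply the space by about the dimension [CN20], or by $\sqrt Q$, where $Q$ is the number of adaptive queries or of significant changes in the answer [BJWY20, HKM+20, CSW+23]. With deletions, $Q$ can be as large as $m$. For streaming algorithms that need not be composable, robustness can cost exponentially more space [KMNS21]. Fixed linear sketches can be broken by adaptive attacks [HW13].

Three recent papers avoid these overheads for problems with geometric structure.

- [G26a] gives a robust turnstile $(1+\varepsilon)$-approximation of $F_2$ in polylogarithmic space, where $F_p=\sum_i|x_i|^p$. For functions with an approximate triangle inequality, including $F_p$ for $p>2$, it gives a $2^{O(C)}$-approximation with space overhead $n^{1/C}$.
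- [G26b] extends the polylogarithmic bound to all $p\in[0,2]$. It also proves a "weak equivalence" for norms: a size-$S$ linear sketch with approximation $D$ yields a robust algorithm, with advice, that has approximation $O(SD)$ and space $\operatorname{poly}(S,\log n)$.
- [G26c] reduces the space for $F_2$ to $\varepsilon^{-2}\operatorname{polylog} n$.

To my knowledge, no approximation-preserving transformation with space $\operatorname{poly}(S,\log m)$ was known, even for norms.

### New results

**Theorem 1.** Every estimation problem with a composable sketch of size $S$ has a robust algorithm using $S^{5/2}\operatorname{polylog}(mS/\delta)$ bits.

**Theorem 2.** For all large $S$ and all $Q\ge S$, there is a turnstile promise decision problem with $n,m\le\operatorname{poly}(S)$ and a linear sketch of size $S$ with the following property. Any algorithm that is correct at $Q$ query times on an adaptive stream, with probability at least $1/2$, needs
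$$\Omega\big(\min\{S\sqrt Q,\ S^{5/2}\}/\log^8 S\big)$$
bits. This holds even with unlimited computation and a free private random oracle.

Together with [HKM+20], these theorems show that the worst-case space for $Q\ge S$ adaptive queries is $\min\{S\sqrt Q,S^{5/2}\}$, up to polylogarithmic factors. The cost grows as $\sqrt Q$ until $Q=S^3$, and then it essentially stops growing.

For large moments our method loses no polynomial factor in $n$.

**Theorem 3.** For fixed $p>2$, there is a robust turnstile algorithm that $(1\pm\varepsilon)$-approximates $F_p$ using $n^{1-2/p}\big(\varepsilon^{-1}\log(nm/\delta)\big)^{O(p)}$ bits.

Up to logarithms, $n^{1-2/p}$ bits are necessary even without adaptivity [CKS03].

**Corollary 4 (adaptive distance estimation).** Suppose a distance can be $D$-approximated, with probability $2/3$, from $S$-bit digests of the two points computed with a shared $S$-bit seed. The digests need not be linear. Then $nS^{5/2}\operatorname{polylog}(nQS/\delta)$ bits suffice to $D$-approximate the distances from $Q$ adaptive queries to all $n$ points of a dataset. For $(1+\varepsilon)$-approximation in $\ell_p^d$, with $p>2$ and polynomially bounded integer coordinates, $nd^{1-2/p}(\varepsilon^{-1}\log(ndQ/\delta))^{O(p)}$ bits suffice.

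This does not conflict with the $\Omega(nd)$ bound of [CN20], whose proof uses exponentially many queries.

**Scope.** These are space bounds. The algorithm of Theorem 1 takes time exponential in $S$. Composability cannot be dropped, by [KMNS21]. Nor can the theorem extend to search problems. Finding a nonzero coordinate has a polylogarithmic linear sketch, but an adversary that repeatedly deletes the reported coordinate makes a robust algorithm recite the whole support.

### Ideas and credit

From [G26a] we take the idea of starting fresh sketches in mid-stream and letting them learn the past from corrections. The chain in which neighbouring predictors move toward each other at unequal rates, analysed by a shared potential, appears in the adaptive data analysis mechanism of [G26c]. Combining private threshold tests with online learning goes back to [HR10].

The new ingredient is what is learned. For each seed separately, we run multiplicative weights over the $2^S$ possible *summaries of the missed prefix*. The prediction averaged over all seeds has small regret, and it can be estimated from a few seeds. A learner stores about $S$ corrections, each costing $S$ bits per seed, and privacy requires about $\sqrt S$ seeds. The product is $S^{5/2}$.

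Like [KMNS21], the lower bound combines fingerprinting [SU15] with bounded-storage encryption. We use parity encryption [Raz16]. The new ingredients are a hierarchy of derived keys and a bound on how fast a small memory can learn many keys at once.

## 2. Two standard tools

**Lemma 5 (testers).** Let $\rho$ be a distribution, let $\tau,\beta\in(0,1/2)$, and let $L\le T$. There is a mechanism holding $k=O(\tau^{-2}\sqrt L\log^2(T/\tau\beta))$ independent samples from $\rho$ that answers up to $T$ adaptive tests $(\phi,b)$, with $\phi$ taking values in $[-1,1]$, until it has said "yes" $L$ times. With probability $1-\beta$, all its answers are *valid*:
$$\text{yes}\Rightarrow \mathbb E_\rho\phi\ge b-\tau,\qquad \text{no}\Rightarrow \mathbb E_\rho\phi\le b+\tau .$$
It evaluates $\phi$ only on its samples and keeps $O(\log(T/\tau\beta))$ further bits.

*Proof.* Run the sparse vector mechanism [DR14, §3.6] on the sample means, with privacy parameters $\epsilon'=c\tau$ and $\delta'=\epsilon'\beta/(8T)$ for a small constant $c$. Its Laplace variables have scale $O(\sqrt{L\log(1/\delta')}/(\epsilon'k))$. With probability $1-\beta/4$, all have magnitude at most $\tau/8$.

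Each $\phi$ is a post-processing of a differentially private transcript. By the generalization theorem [BNS+16, Theorem 7.2], its sample mean is within $O(\epsilon')$ of its true mean, except with probability $\delta'/\epsilon'$. Take a union bound over the tests. The remaining slack covers rounding $\phi$ and the noise to $O(\log(T/\tau\beta))$ bits. ∎

**Hedge** (see [AHK12]). Let $\mathcal E$ be a finite set of experts, let $x_1,\dots,x_\ell\in[-1,1]^{\mathcal E}$, and let $0<\tau\le1$. Let $w_j$ be the distribution with $w_j(e)\propto\exp(\tau\sum_{l<j}x_l(e))$. Then every expert $e$ satisfies
$$\sum_{j\le \ell}\big(x_j(e)-\langle w_j,x_j\rangle\big)\le \frac{\ln|\mathcal E|}{\tau}+\tau\ell. \tag{1}$$

## 3. The transformation

We prove one statement that yields both Theorems 1 and 3. Let $F(\sigma,\theta)\in[0,1]$ depend on the stream and on an $S$-bit query label $\theta$.

An *$(S,K,\tau)$-scheme* for $F$ consists of:

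- a distribution $\rho$ on $S$-bit seeds;
- an $S$-bit summary $\mathrm{sk}_r(v)$ that can be maintained as $v$ grows;
- a set $Y$ of at most $2^K$ *hints*, where $K\ge1$;
- a function $g$ with values in $[0,1]$.

A prefix $u$ is *hintable* if there is a map $r\mapsto y_u(r)\in Y$ such that
$$\big|\mathbb E_r\, g(r,y_u(r),\mathrm{sk}_r(v),\theta)-F(uv,\theta)\big|\le\tau\qquad\text{for all $\theta$ and all $v$ with }|uv|\le m .$$
We require that the empty prefix is hintable by a known map $y_\emptyset$. We also require that each non-hintable $u$ has $F(u,\theta)\le\tau$ for all $\theta$. The scheme is *total* if every prefix is hintable.

**Proposition 6.** Let $Q\ge2$, $\alpha\in(0,1)$, $H=\lceil\log_2Q\rceil$ and $\tau=\alpha/(18H)$. Given an $(S,K,\tau)$-scheme, one can answer $Q$ adaptive queries $\theta$, interleaved with adaptive updates, so that with probability $1-\delta$ every answer is within $\alpha$ of the current $F(\sigma,\theta)$. The space is
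$$SK^{5/2}\operatorname{poly}(\alpha^{-1}\log(QK/\delta)).$$
For a total scheme, $K^{5/2}$ improves to $K^{3/2}$.

Let $L$ be the least positive integer such that
$$L\ge 2A/\tau+7,\qquad\text{where } A=1+\ln(L2^K)/\tau .$$
Then $L=O(\tau^{-2}(K+\log(1/\tau)))$. Put $J=1$ for a total scheme and $J=L$ otherwise. Write $\sigma(t',t]$ for updates $t'+1,\dots,t$.

### 3.1 Learners

A *learner* may start at any time. It keeps at most $L$ records $(t_j,\theta_j,c_j)$. A record consists of the time and query label at which it was made, and a coefficient $c_j\in[-1,1]$. The learner's experts are the pairs $(i,y)\in[J]\times Y$.

Suppose it has $j-1$ records, the time is $t$, and the query is $\theta$. For every seed $r$, define
$$f^r_j(i,y)=\begin{cases} g(r,y,\mathrm{sk}_r(\sigma(t_i,t]),\theta)& i<j,\\ 0& i\ge j.\end{cases}$$
When record $j$ is made, $f^r_j$ is frozen at its current value. Define
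$$w^r_j(e)\propto\exp\Big(\tau\sum_{l<j}c_lf^r_l(e)\Big),\qquad \phi(r)=\langle w^r_j,f^r_j\rangle .$$
The learner's *prediction* is $\mathbb E_{r\sim\rho}\phi(r)$.

The algorithm never computes this expectation. For a single seed, however, $\phi(r)$ can be computed from $O(JLS)$ stored bits: the seed, the labels and coefficients, and the summaries of $\sigma(t_i,t_l]$ and $\sigma(t_i,t]$ for $i\le J$ and $i<l\le L$. All these segments begin after the learner starts.

**Lemma 7.** Consider any stream and any list of $\ell\le L$ records. Let $\pi_j$ be the prediction at the moment record $j$ is made, and let $F_j=F(\sigma(0,t_j],\theta_j)$. Then
$$\sum_{j\le\ell}c_j(F_j-\pi_j)\le A+2\tau\ell .$$

*Proof.* Assume $\ell\geq1$. Let $i$ be the first index for which $u=\sigma(0,t_i]$ is hintable, and put $e(r)=(i,y_u(r))$. For a total scheme, $i=1$. If there is no such index, then $J=L$, and we take $e(r)=(L,y)$ for an arbitrary $y$. That expert always predicts zero.

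For $j<i$, or for all $j$ if $i$ does not exist, we have $f^r_j(e(r))=0$ and $F_j\le\tau$. For $j>i$, hintability gives $|\mathbb E_rf^r_j(e(r))-F_j|\le\tau$. For $j=i$, the difference is at most $1$.

Now apply (1) for each seed, with $x_j=c_jf^r_j$ and expert $e(r)$, and average over $r$. ∎

This lemma is deterministic, so it holds however the records were chosen.

### 3.2 The algorithm

There are levels $0,1,\dots,H$. Each has its own tester from Lemma 5, whose samples are seeds.

Level $0$ uses $\phi_0(r)=g(r,y_\emptyset(r),\mathrm{sk}_r(\sigma(0,t]),\theta)$ and is never replaced. Each level $h\ge1$ has a learner, with current function $\phi_h$. Write $\mu_h=\mathbb E_\rho\phi_h$, and write $F$ for the current target value. Then $|\mu_0-F|\le\tau$. Set $b_h=\tau+15\tau(H-h)$.

To answer a query, repeat the following *round* until an answer is produced.

1. **Propose.** At level $H$, test $(\phi_H,j\tau)$ for $j=\lceil1/\tau\rceil,\dots,-2$ in decreasing order. Stop at the first yes and put $a=j\tau$.
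2. **Check.** For $h=H,\dots,1$ and $s=\pm1$, test $(s\phi_{h-1},\,sa+b_{h-1})$ at level $h-1$. Stop at the first yes, and call it an *$h$-conflict* with sign $s$.
3. **Answer or learn.** If there is no conflict, answer $a$. On an $h$-conflict, level $h$ makes a record with coefficient $s$, and level $h-1$ makes a record with coefficient $-s/2$. Records at level $0$ are used only in the analysis.
4. **Replace.** Give one *charge* to each level that said yes or made a record in this round. Any level $h\ge1$ whose current learner has received $L$ charges gets an empty learner and a new tester with fresh seeds.

The algorithm gives up if step 1 finds no yes, if level $0$ receives $L$ charges, or if more than $QL$ rounds are needed.

### 3.3 Proof of Proposition 6

**Validity and space.** A round creates at most three charges, so at most $H+1+3Q\le5Q$ testers are ever used. Each receives $T=O(QL/\tau)$ tests and says yes at most $L$ times.

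The functions sent to a tester are determined by the stream, the queries and the earlier yes/no answers. Its seeds influence the rest of the execution only through its own answers. The adversary and the other testers together therefore form a legitimate analyst for Lemma 5. With $\beta=\delta/(5Q)$, all tests are valid with probability $1-\delta$. Assume this from now on.

The space is $O(HkJLS)$, which is the claimed bound.

**Accuracy.** Step 1 finds a yes, and it gives $|\mu_H-a|\le2\tau=b_H+\tau$. A level $h$ that says no for both signs likewise has $|\mu_h-a|\le b_h+\tau$. Thus every answer satisfies
$$|a-F|\le b_0+2\tau\le18H\tau=\alpha .$$
At an $h$-conflict with sign $s$, the same bounds give
$$s(\mu_{h-1}-\mu_h)\ge (b_{h-1}-\tau)-(b_h+\tau)=13\tau. \tag{2}$$

**The algorithm does not give up.** Consider the execution up to the end of any round. Let $N_h$ count the $h$-conflicts, with $N_0=0$, and put $W=\sum_{h=1}^H2^{-h}N_h$. Let $n_h$ count all charges to level $h$, over all its learners.

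For $h<H$ we have $n_h=N_h+N_{h+1}$. Also $n_H\le Q+\sum_hN_h$. Since $Q\le 2^H$,
$$\sum_{h=0}^H2^{-h}n_h\le4W+1. \tag{3}$$

Let $G_h$ be the sum of $c\,(F-\mu_h)$ over all records made at level $h$, where $c$ is the record's coefficient. Then $G_0\le\tau n_0$. Level $h\ge1$ has used at most $1+n_h/L$ learners, and $A/L\le\tau$. Lemma 7 therefore gives $G_h\le A+3\tau n_h$.

An $h$-conflict contributes to $\sum_h2^{-h}G_h$ exactly
$$2^{-h}s(F-\mu_h)-2^{-h}s(F-\mu_{h-1})=2^{-h}s(\mu_{h-1}-\mu_h).$$
The unknown value $F$ cancels. By (2) and (3),
$$13\tau W\le\sum_{h=0}^H2^{-h}G_h\le A+3\tau(4W+1).$$
Hence $W\le A/\tau+3\le(L-1)/2$.

It follows that $n_0=N_1\le2W<L$. The total number of conflicts is at most $2^HW\le Q(L-1)$, so $QL$ rounds suffice. ∎

## 4. Upper bounds

### Proof of Theorem 1

The decoder has at most $4^S$ possible outputs $\theta_1<\dots<\theta_R$. Define
$$F(\sigma,\theta)=\Pr_r[\mathrm{dec}(r,\mathrm{sk}_r(\sigma))\ge\theta],\qquad g(r,y,s,\theta)=\mathbf 1[\mathrm{dec}(r,y\oplus_rs)\ge\theta],$$
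extending the merge and the decoder arbitrarily to all strings. With $y_u(r)=\mathrm{sk}_r(u)$, this is a total $(2S,S,0)$-scheme. Apply Proposition 6 with $\alpha=1/10$ and $Q=O(mS)$.

After each update, use binary search to find an $i$ such that the answer for $\theta_i$ is at least $1/2$ and the answer for $\theta_{i+1}$ is below $1/2$. At the endpoints $\theta_1$ and $\theta_{R+1}=\infty$, use the exact values $1$ and $0$. Output $\theta_i$.

Both events $\mathrm{dec}\ge\theta_i$ and $\mathrm{dec}\le\theta_i$ have probability at least $0.4>1/3$. So $I(\sigma)$ contains a point at least $\theta_i$ and a point at most $\theta_i$. Being an interval, it contains $\theta_i$. ∎

### Proof of Theorem 3

We build a scheme with long summaries but very short hints, using precision sampling [AKO11]. Constants may depend on $p$, and we may assume that $\varepsilon$ is small.

Fix a scale $\lambda=2^j$. Let $x_v$ be the frequency vector of the string $v$, divided by $\lambda^{1/p}$. Take $\alpha=\varepsilon^2$ and $Q=m$, and let $\tau$ be as in Proposition 6. Put $\kappa=\tau/7$ and $R=2(2/\kappa)^{1/p}$.

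Let $P$ be the least power of two with $P\ge n/\kappa$. Let $\xi_1,\dots,\xi_n$ be pairwise independent and uniform on $\{1/P,2/P,\dots,1\}$, and put $D=\operatorname{diag}(\xi_i^{-1/p})$. For $s>0$,
$$\min\{1,|x_i/s|^p\}-1/P\le\Pr[|(Dx)_i|>s]\le\Pr[|(Dx)_i|\ge s]\le|x_i/s|^p. \tag{4}$$
Let $\psi(s)=\min\{1,\max\{0,2-s\}\}$ and $F(\sigma)=\mathbb E\,\psi(\|Dx_\sigma\|_\infty)$. There is no query label.

**Large vectors have small $F$.** Suppose $\|x_\sigma\|_p>R$. If some coordinate of $x_\sigma$ exceeds $2$ in magnitude, then $F(\sigma)=0$. Otherwise, let $Z$ count the coordinates of $Dx_\sigma$ exceeding $2$ in magnitude. By (4), $\mathbb EZ\ge2/\kappa-\kappa\ge1/\kappa$, and pairwise independence gives $\operatorname{Var}Z\le\mathbb EZ$. Chebyshev's inequality yields
$$F(\sigma)\le\Pr[Z=0]\le\kappa. \tag{5}$$

**Hints.** Let $Y$ consist of the vectors with at most $R^p/\kappa^{p+1}$ nonzero entries, each a multiple of $\kappa$ of magnitude at most $R\kappa^{-1/p}$. Then $K=O(\kappa^{-p-2}\log(n/\kappa))$.

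For $\|x_u\|_p\le R$, round each entry of $Dx_u$ toward zero to a multiple of $\kappa$. Let $y_u$ be the result if it lies in $Y$, and $0$ otherwise. By (4) and Markov's inequality, $\|y_u-Dx_u\|_\infty\le\kappa$ with probability at least $1-2\kappa$. In particular, $y_\emptyset=0$.

**Summaries.** The summary of $v$ has two parts. The first is a non-adaptive sketch that estimates $\|x_v\|_p$ within a factor $2$, with probability $1-\kappa$. It takes $n^{1-2/p}\operatorname{polylog}(nm/\kappa)$ bits [AKO11].

The second is a CountSketch [CCF04] of $Dx_v$. With $O(b\log(n/\kappa))$ counters, CountSketch recovers any fixed vector $z$ to $\ell_\infty$ error $\|z\|_2/\sqrt b$, with probability $1-\kappa$. If $\|x_v\|_p\le8R$, then
$$\mathbb E\|Dx_v\|_2^2\le\tfrac p{p-2}\|x_v\|_2^2=O(R^2n^{1-2/p}).$$
In that case, $b=O(R^2n^{1-2/p}/\kappa^3)$ gives a vector $\hat z$ with $\|\hat z-Dx_v\|_\infty\le\kappa$, with probability $1-2\kappa$. Precision of $O(\log(nm/\kappa))$ bits suffices.

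**The function $g$.** Let $g=0$ if the norm estimate exceeds $4R$, and let $g=\psi(\|y+\hat z\|_\infty)$ otherwise. Suppose $\|x_u\|_p\le R$ and $y=y_u$. There are three cases.

- If $\|x_v\|_p\le2R$, then $g$ is within $2\kappa$ of $\psi(\|Dx_{uv}\|_\infty)$, except with probability $5\kappa$.
- If $2R<\|x_v\|_p\le8R$, then $F(uv)\le\kappa$ by (5), and $0\le\mathbb Eg\le F(uv)+6\kappa$.
- If $\|x_v\|_p>8R$, then both $F(uv)$ and $\mathbb Eg$ are at most $\kappa$.

In every case $|\mathbb Eg-F(uv)|\le\tau$, so $u$ is hintable. All other prefixes are covered by (5). Proposition 6 therefore tracks $F$ to within $\varepsilon^2$ in the claimed space.

**Recovering the moment.** Put $\omega=\|x_\sigma\|_p^p=F_p/\lambda$. For $\omega\le1$ and $s\in[1,2]$, (4) and Bonferroni's inequality give
$$\omega s^{-p}-\kappa-\omega^2/2\le\Pr[\|Dx_\sigma\|_\infty>s]\le\omega s^{-p}.$$
The integral of this probability over $s\in[1,2]$ is $1-F(\sigma)$. So if $a$ is the tracked value, then
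$$\hat\omega:=\frac{1-a}{\int_1^2s^{-p}ds}=\omega\pm O(\omega^2+\varepsilon^2).$$

Run $O(\log(nm/\varepsilon))$ scales independently, dividing the failure probability among them. The scales range from one where $\omega\le\varepsilon$ always holds down to $\lambda=1$. Scan them in this order, and output $\lambda\hat\omega$ at the first scale with $\hat\omega\ge\varepsilon$. Output $0$ if there is none.

If $F_p=0$, the output is $0$. Otherwise $F_p\ge1$, so some scale has $\omega\in[2\varepsilon,4\varepsilon]$, and the scan stops there or earlier. At the stopping scale $\omega=\Theta(\varepsilon)$, so the relative error is $O(\varepsilon)$. Rescale $\varepsilon$. ∎

### Proof of Corollary 4

For each data point $x$, consider the stream $x,q_1,q_2,\dots$. Summarize a string by the digests of its first and last symbols. This is a composable sketch of size $O(S)$ for the distance between them. Apply Theorem 1 to each data point, with failure probability $\delta/n$.

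For $\ell_p$, apply Theorem 3 instead. Insert $x$, and for each query subtract $q$, read the estimate, and add $q$ back. ∎

## 5. The lower bound

Notation is local to this section, and $\log$ is base two. We first show that a small-memory algorithm behaves like a player who can read only a few coordinates of an encrypted vector. We then defeat every such player by fingerprinting.

### 5.1 The problem and the stream

Let $d$ be a large power of two, and let $T$ be a power of two with $2d\le T\le d^3$. Define
$$k_H=\log(T/d),\qquad H=\lfloor\log\log(T/d)\rfloor+1,\qquad k_{h-1}=\lfloor k_h/2\rfloor,$$
$$T_h=d2^{k_h},\qquad B_h=T_h/T_{h-1},\qquad d_h=8^hd,\qquad N=d^4 .$$
Then $T_0=d$, $T_H=T$ and $d_H\le d(4\log d)^3$. For $1\le h\le H$,
$$T_{h-1}\le d^2,\qquad \sqrt{T_h}/T_{h-1}\le\sqrt{2/d}. \tag{6}$$

The input vector, read modulo $2$, consists of $N$ triples $(z_i,q_i,e_i)\in\mathbb F_2^{d_H}\times\mathbb F_2^{d_H}\times\mathbb F_2$. Let $f$ be the fraction of indices with $e_i+\langle q_i,z_i\rangle=1$. The task is to answer $1$ if $f\ge2/3$ and $0$ if $f\le1/3$. Storing one random triple is a linear sketch of size $O(d\log^3d)$.

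The adversary first inserts uniformly random *keys* $z_i$. In each round $t=1,\dots,T$, it chooses a *plaintext* $c_t\in\{0,1\}^N$ and inserts the *ciphertexts*
$$(q_{t,i},\ c_{t,i}+\langle q_{t,i},z_i\rangle),\qquad i\in[N].$$
It reads the answer $a_t\in\{0,1\}$ and then deletes these ciphertexts. In round $t$, the fraction $f$ is the mean of $c_t$.

For each $i$, the sequence $(q_{t,i})_t$ is drawn independently from $\mathcal Q_H$. Here $\mathcal Q_h$ is the following distribution on sequences of $T_h$ vectors in $\mathbb F_2^{d_h}$.

- $\mathcal Q_0$ lists the standard basis in order.
- $\mathcal Q_h$ concatenates $B_h$ independent blocks. For each block, draw a uniform $d_{h-1}\times d_h$ matrix $A$ and a sequence $(q'_t)\sim\mathcal Q_{h-1}$, and output $(A^\top q'_t)$.

Since $\langle A^\top q',z\rangle=\langle q',Az\rangle$, each block is encrypted under a shorter *derived key* $Az$.

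### 5.2 Learning many keys is slow

Let $\nu$ be a distribution on $(\mathbb F_2^{8b})^U$, where $U\subseteq[N]$ and $b\ge d$. Call $\nu$ *dense* if $\nu(z_J=\alpha)\le2^{-4b|J|}$ for every $J\subseteq U$ and every $\alpha$. Its *deficiency* is
$$\operatorname{def}(\nu)=8b|U|-\operatorname{Ent}(\nu)\ge0,$$
where $\operatorname{Ent}$ is Shannon entropy. Put $\zeta=\sqrt{N2^{-d}}$.

**Lemma 8.** Let $z\sim\nu$ with $\nu$ dense. Let $A_i$ be independent uniform $b\times8b$ matrices, and put $X=(A_i,A_iz_i)_{i\in U}$.

(a) $X$ is within total variation distance $\zeta$ of uniform.

(b) If $W$ is a function of $X$ and independent randomness, and takes at most $2^\ell$ values, then $I(z;W)\le2+2\ell/b$.

*Proof.* For $g\ge0$, define
$$(\mathcal Tg)(A,y)=2^{b|U|}\,\mathbb E_{z\sim\nu}\big[g(z)\,\mathbf 1\{A_iz_i=y_i\ \forall i\}\big].$$
Norms of $g$ are taken under $\nu$, and norms of $\mathcal Tg$ under the uniform measure.

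A uniformly random affine map takes independent uniform values at affinely independent points. If it vanishes at those points, it vanishes on their affine span. Hence, for an integer $1\le r\le b$,
$$\|\mathcal Tg\|_r^r=\mathbb E_{z^1,\dots,z^r\sim\nu}\prod_{j=1}^rg(z^j)\,2^{bn_j},$$
where $n_j$ counts the indices $i$ for which $z^j_i$ lies in the affine span of $z^1_i,\dots,z^{j-1}_i$.

Fix $z^1,\dots,z^{j-1}$. Each span has at most $2^b$ points. Summing over the possible sets $J$ of indices counted by $n_j$, density gives
$$\mathbb E_{z^j}2^{2bn_j}\le\sum_{J\subseteq U}2^{2b|J|}\,2^{b|J|}\,2^{-4b|J|}\le(1+2^{-b})^N\le1+2\zeta^2 .$$
Apply Cauchy–Schwarz to $z^r$, then to $z^{r-1}$, and so on. We obtain
$$\|\mathcal Tg\|_r\le\sqrt{1+2\zeta^2}\,\|g\|_2. \tag{7}$$

The function $\mathcal T1$ is the density of $X$. Taking $r=2$ in (7) gives $\|\mathcal T1-1\|_2^2\le2\zeta^2$, which proves (a).

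For (b), condition on the independent randomness. This can only increase the mutual information. For a value $w$, let $P_w=\Pr[W=w]>0$. Let $E_w$ be the set of $X$ producing $w$, and let $u_w$ be its uniform measure. The posterior density of $z$ relative to $\nu$ is $g(z)=\Pr[W=w\mid z]/P_w$. Hölder's inequality and (7) with $r=b$ give
$$P_w\|g\|_2^2=\mathbb E_{\rm unif}[\mathbf 1_{E_w}\mathcal Tg]\le2u_w^{1-1/b}\|g\|_2 .$$
By Jensen's inequality,
$$\mathbb E_\nu[g\log g]\le\log\|g\|_2^2\le2+2\Big(1-\frac1b\Big)\log\frac{u_w}{P_w}+\frac2b\log\frac1{P_w}.$$
Average over $w$. The left side becomes $I(z;W)$. On the right, $\sum_wP_w\log(u_w/P_w)\le0$ and $\operatorname{Ent}(W)\le\ell$. ∎

The next lemma is the density-restoring partition of [GPW17], stated for Shannon entropy.

**Lemma 9.** The support of any $\nu$ has a partition with the following properties. On each part, $z_J$ is constant for some $J\subseteq U$, and the conditional law $\nu'$ of $z_{U\setminus J}$ is dense. For the part containing $z\sim\nu$,
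$$\mathbb E\operatorname{def}(\nu')+4b\,\mathbb E|J|\le\operatorname{def}(\nu)+2 .$$

*Proof.* Condition $\nu$ on the points not yet assigned to a part. Choose an inclusion-maximal $J$ for which some event $z_J=\alpha$ has conditional probability at least $2^{-4b|J|}$. The empty set qualifies, so such a $J$ exists. Make the unassigned points in this event the next part, and repeat. Maximality gives density.

Let part $l$ have mass $p_l$, and let $s_l$ be the unassigned mass just before it was chosen. Then $p_l\ge s_l2^{-4b|J_l|}$, so
$$\operatorname{Ent}(\text{part})\le4b\,\mathbb E|J|+\sum_lp_l\log\frac1{s_l}\le4b\,\mathbb E|J|+\int_0^1\log\frac1s\,ds\le 4b\,\mathbb E|J|+2 .$$
Finally, the chain rule gives $\mathbb E\operatorname{def}(\nu')=\operatorname{def}(\nu)-8b\,\mathbb E|J|+\operatorname{Ent}(\text{part})$. ∎

### 5.3 Simulating a small-memory algorithm

A *sender* is a deterministic rule that chooses $c_t$ from $a_1,\dots,a_{t-1}$.

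A *level-$h$ receiver with hidden set $U$* is a deterministic machine with an $M$-bit state, a fixed initial state, and arbitrary time-dependent transitions. It runs for $T_h$ rounds. In round $t$, it reads $c_{t,i}$ for $i\notin U$ and the ciphertexts for $i\in U$, and it outputs $a_t$. The keys follow a distribution $\nu$ on $(\mathbb F_2^{d_h})^U$. The $q$-sequences are drawn independently from $\mathcal Q_h$. The *outcome* is the sequence of answers together with the final state.

A *simulator* is randomized and has unlimited memory, but receives no ciphertexts. Each round proceeds as follows.

1. It may *open* indices in $U$ that are not currently open. Each opening lasts for a declared interval $I$ of rounds starting now, and costs $\sqrt{|I|}$.
2. It sees $c_{t,i}$ for the open indices and for $i\notin U$, and it outputs $a_t$.
3. It is then shown all of $c_t$.

At the end it outputs a state, so it too has an outcome.

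Put $\kappa_h=8^{1-h}(1+M/d^2)$ and $\epsilon_0=C_0=0$, and define
$$\epsilon_h=B_h(\epsilon_{h-1}+\zeta),\qquad C_h=B_hC_{h-1}+(B_h\kappa_h+N\epsilon_h)\sqrt{T_h}.$$

**Lemma 10.** Fix a level-$h$ receiver and a key distribution $\nu$, with $\nu$ uniform if $h=0$. There is a simulator such that, for every sender, the real and simulated outcomes are within total variation distance $\epsilon_h$, and the expected cost is at most $C_h+\operatorname{def}(\nu)\sqrt{T_h}/d$.

*Proof.* At level $0$, the keys are one-time pads. The simulator feeds the receiver uniform ciphertext bits and opens nothing. Now let $h\ge1$ and put $b=d_{h-1}$.

*An annotated real process.* We maintain a history, a shrinking hidden set $U$, and the posterior law of $z_U$ given the history. Each of the $B_h$ blocks has two steps.

(i) Apply Lemma 9 to the posterior, and add the part containing $z_U$ to the history. This reveals the keys in a set $J$. Remove $J$ from $U$. The posterior is now dense.

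(ii) Run the block. Add its answers and final state, together denoted $W$, to the history, and update the posterior.

The matrices and $q$-sequences are not added to the history. Those of the next block are independent of the history and the keys.

In step (ii), put $y_i=A_iz_i$. A hidden index has ciphertexts of the form $(A_i^\top q',\,c+\langle q',y_i\rangle)$. The ciphertexts of a revealed index can be made from its plaintexts, its known key and fresh randomness. So, given the history, $W$ is a function of $X=(A_i,y_i)_{i\in U}$ and independent randomness. By (6), it takes at most $2^{M+d^2}$ values.

Step (ii) increases the expected deficiency by the mutual information between $z_U$ and $W$. By Lemma 8(b), this is at most $2+2(M+d^2)/b$. Sum this bound and Lemma 9 over the blocks, and use that deficiency is nonnegative:
$$\mathbb E[\#\text{revealed keys}]\le\frac{\operatorname{def}(\nu)+B_h\big(4+2(M+d^2)/b\big)}{4b}\le\frac{\operatorname{def}(\nu)}d+B_h\kappa_h. \tag{8}$$

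*The simulator.* In step (i), it samples a part from the current posterior. It opens the indices in $J$ until round $T_h$.

In step (ii), it samples the matrices $A_i$ of the hidden indices and the block's $q$-sequences of the revealed indices. Hard-wiring these and the revealed keys gives a level-$(h-1)$ receiver with the current hidden set and keys $y_i$. The simulator obtains $W$ by running the inductive simulator for that receiver with *uniform* keys.

It then performs the Bayes update of the real process. This needs no knowledge of the sender. The simulator has now seen the block's plaintexts, and the likelihood of $W$ given $z_U$ equals the probability that the receiver produces $W$ when fed these fixed plaintexts. If $W$ is impossible in the real process, the simulator opens nothing more and gives arbitrary outputs.

*Comparison.* From a common history, step (i) has the same law in both processes. In step (ii), the laws of $W$ differ by at most $\zeta+\epsilon_{h-1}$, by Lemma 8(a) and induction. The full histories, including the revealed sets, therefore differ by at most $\epsilon_h$.

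The expected number of indices opened in step (i) thus exceeds the bound (8) by at most $N\epsilon_h$. Each costs at most $\sqrt{T_h}$. The inner simulators cost at most $B_hC_{h-1}$ in expectation. ∎

The recurrences give $\epsilon_h\le hT_h\zeta=2^{-\Omega(d)}$. By (6),
$$\frac{C_H}T\le\sum_{h=1}^H\big(\kappa_h\sqrt{2/d}+N\epsilon_h\big)\le\frac{2(1+M/d^2)}{\sqrt d}$$
for large $d$.

Now take a streaming algorithm with $M$ bits of memory. Condition on all its coins and on its state after the keys are inserted. It becomes a level-$H$ receiver with $U=[N]$. The posterior of the keys has expected deficiency at most $M$.

Sampling the coins and this state, and then applying Lemma 10, gives a single simulator. Against every sender, its answers are within total variation distance $o(1)$ of the algorithm's. Since $d\sqrt T\le d^{5/2}$,
$$\mathbb E[\text{cost}]\le C_H+\frac{M\sqrt T}d\le T\Big(\frac2{\sqrt d}+\frac{3M}{d\sqrt T}\Big). \tag{9}$$

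### 5.4 The attack: proof of Theorem 2

Independently in each round, draw $p_t$ uniformly from $[0,1]$, and draw independent bits $b_{t,i}$ with mean $p_t$. The *score* of index $i$ on an interval $I$ of rounds is
$$\sum_{t\in I}a_t(b_{t,i}-p_t).$$
Put $\lambda=2\sqrt{\ln T}$. Retire $i$ permanently as soon as its score on some interval $I$ exceeds $\lambda\sqrt{|I|}$. Use the plaintext $c_{t,i}=b_{t,i}$ if $i$ has not been retired, and $c_{t,i}=0$ otherwise. For each fixing of all the $p_t$ and $b_{t,i}$, this is a sender.

**Few indices are retired.** Fix the $p_t$ and any answer sequence. By Hoeffding's inequality, each index is retired with probability at most $T^2e^{-2\lambda^2}\le1/200$, independently of the others. A union bound over the $2^T$ answer sequences shows that more than $N/100$ indices are retired with probability at most $2^Te^{-\Omega(N)}=o(1)$.

With probability $1-o(1)$, the mean of $(b_{t,i})_i$ is also within $1/100$ of $p_t$ in every round. When both events hold, the mean of $c_t$ is always within $1/50$ of $p_t$.

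Call round $t$ *bad* if $p_t\ge3/4$ and $a_t=0$, or if $p_t\le1/4$ and $a_t=1$. An algorithm that succeeds with probability $1/2$ has no bad round with probability at least $1/2-o(1)$. Its simulator therefore has no bad round with probability at least $1/3$. From now on we consider the simulator.

Let $G_t$ indicate that no round before $t$ was bad. Let $K_t$ be the set of indices that are open and not retired in round $t$. Put
$$Z=\sum_{t=1}^TG_t\,a_t\sum_{i\in K_t}(b_{t,i}-p_t).$$

**Upper bound on $Z$.** An opening of $i$ for an interval $I$ contributes the score of $i$ on an initial segment of $I$. The index was not retired before the last round of that segment, so this score is at most $\lambda\sqrt{|I|}+1$. Therefore
$$Z\le(\lambda+1)\cdot\text{cost}. \tag{10}$$

**Lower bound on $\mathbb EZ$.** Condition on the simulator's coins and on everything before round $t$. Then $G_t$ and $K_t$ are fixed, and $a_t$ is a function of $(b_{t,i})_{i\in K_t}$. Let $\pi(p)=\Pr[a_t=1\mid p_t=p]$. Differentiating the product Bernoulli law and integrating by parts gives the usual fingerprinting identity:
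$$\mathbb E\Big[a_t\sum_{i\in K_t}(b_{t,i}-p_t)\Big]=\int_0^1p(1-p)\pi'(p)\,dp=\mathbb E[(2p_t-1)a_t].$$

Let $\chi(p)=2p-1$ on $(\frac14,\frac12)\cup[\frac34,1]$, and let $\chi(p)=0$ elsewhere. Then $\int_0^1\chi=1/8$, and pointwise
$$(2p_t-1)a_t\ge\chi(p_t)-\mathbf 1[t\text{ is bad}].$$
We have $\mathbb EG_t\ge1/3$ and $\sum_tG_t\mathbf 1[t\text{ is bad}]\le1$. Hence $\mathbb EZ\ge T/24-1$.

**Conclusion.** Combining this with (9) and (10) gives
$$\frac1{24}-\frac1T\le(\lambda+1)\Big(\frac2{\sqrt d}+\frac{3M}{d\sqrt T}\Big).$$
Since $\lambda=O(\sqrt{\log d})$, we conclude that $M=\Omega(d\sqrt{T/\log d})$.

Given $S$ and $Q\ge S$, choose a power of two $d=\Theta(S/\log^3S)$ so that the sketch has size at most $S$. Let $T$ be the largest power of two not exceeding $\min\{Q,d^3\}$. The dimension and stream length are $\operatorname{poly}(S)$, the adversary reads only $T\le Q$ answers, and
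$$M=\Omega\big(\min\{S\sqrt Q,\ S^{5/2}\}/\log^8S\big).\qquad∎$$
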